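# Amenable Traces on Locally Reflexive C\*-algebras Need Not Be Quasidiagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple, separable, unital C\*-algebra which is locally reflexive, satisfies the Universal Coefficient Theorem and has a unique trace, whose GNS representation generates the hyperfinite II$_1$-factor, but which is not quasidiagonal. In particular, exactness cannot be weakened to local reflexivity in the quasidiagonality theorem of Tikuisis–White–Winter and Gabe.

## Chapter 1. Introduction

Connes' classification of injective factors [Co] showed that an invariant mean is enough to produce matrix approximations in the 2-norm. Much of the structure theory of finite C\*-algebras depends on improving these to approximations in the operator norm. Brown's memoir [Br] isolated this problem as a comparison between two kinds of traces.

**Definition 1.1.** A tracial state $\tau$ on a separable unital C\*-algebra $A$ is *amenable* if there are u.c.p. maps $\psi_k:A\to M_{n(k)}$ such that $\mathrm{tr}\circ\psi_k\to\tau$ pointwise and $\|\psi_k(ab)-\psi_k(a)\psi_k(b)\|_2\to0$ for all $a,b$. It is *quasidiagonal* if the last limit can be arranged in the operator norm. The algebra $A$ is *quasidiagonal* if it has u.c.p. maps to matrix algebras which are asymptotically multiplicative and asymptotically isometric in the operator norm.

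An algebra with a faithful quasidiagonal trace is quasidiagonal [Br, proof of Proposition 4.1.3]. The memoir asks whether every amenable trace is quasidiagonal, and its sharpest results on these traces are proved under the following hypothesis.

**Definition 1.2** ([EH]). $A$ is *locally reflexive* if, for every finite dimensional operator system $X\subset A^{**}$, the inclusion of $X$ is a point weak-$*$ limit of u.c.p. maps $X\to A$.

Exact algebras are locally reflexive [Ki]. On a locally reflexive algebra, amenable and quasidiagonal traces are automatically uniform, and a trace is amenable exactly when its GNS von Neumann algebra is hyperfinite [Br, Theorem 4.3.3, Corollary 4.3.4]. If the hyperfinite II$_1$-factor $R$ were quasidiagonal, then all amenable traces on such algebras would be quasidiagonal [Br, Corollary 6.6.5].

Two later theorems frame the problem. Tikuisis, White and Winter [TWW] proved that faithful traces on separable nuclear algebras satisfying the Universal Coefficient Theorem (UCT) are quasidiagonal, and Gabe [Ga] extended this to faithful amenable traces on separable *exact* algebras satisfying the UCT. In the other direction, Ozawa [Oz] recently proved that $R$ is not quasidiagonal, so the general question has a negative answer. Since $R$ is not locally reflexive, this statement leaves the locally reflexive case open. Zhao and Dong [ZD2] have now shown that local reflexivity is strictly weaker than exactness. We prove that quasidiagonality is lost between the two.

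**Main Theorem.** *There is a simple, separable, unital C\*-algebra $A$ such that:*

1. *$A$ is locally reflexive and satisfies the UCT;*
2. *$A$ has a unique tracial state $\tau$, and $\pi_\tau(A)''\cong R$;*
3. *$A$ is not quasidiagonal.*

*In particular, $\tau$ is amenable and is not quasidiagonal.*

The algebra is not exact. We do not settle the Blackadar–Kirchberg problem [BK] for nuclear algebras without the UCT. Since the construction has several independent parts, we describe them first.

**1.1. The obstruction.** We build an infinite graph from expanders $X_n$, consecutive ones overlapping in a fixed proportion of their vertices, and embed it in a group $\Gamma$. The constant functions on the $X_n$ give a sequence of projections which vanishes at infinity under every c.p. map into a matrix algebra. These are ghost projections in the sense of [HLS]. We cut them down to a cone in $\Gamma$ which opens in the direction of increasing $n$. A single operator inequality then says that an approximate representation which detects the $n$th ghost also detects the next. So it can detect none of them. A trace, however, can detect them all, by giving them summable weights.

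The use of spectral gaps against quasidiagonality goes back to Wassermann [Wa], and our argument is in the tradition of [Wa] and [Oz]. It does not use property T.

**1.2. Local reflexivity.** Most of the work lies here, since ghosts make uniform Roe algebras fail local reflexivity [Sa]. We show that a representation of the Roe algebra of $\Gamma$ is spanned by injective parts and by a part where the vectors are spread evenly over large expanders. On the latter, $\Gamma$ has square summable coefficients. The cone is then chosen so that, near a large expander, it is seen only through a homomorphism $\Gamma\to\mathbb Z$.

The first locally reflexive, non-exact group algebra is due to [ZD2]. We need a different group and a result with coefficients, so we give a complete proof. We do use the permanence theorems of [ZD1], and the small cancellation results of Osajda [Os] and Gruber–Sisto [GS].

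**1.3. The UCT and simplicity.** Letting the cone slide along $\mathbb R$ produces a Wiener–Hopf algebra, which is KK-contractible as in [Ri]. We then pass to a simple algebra by iterating Pimsner's Toeplitz construction [Pi]. The correspondences are modelled on those of Kumjian [Ku], and the traces are induced through the Fock module as in [LN].

## Chapter 2. Notation, definitions and useful facts

We write $\odot$ and $\otimes$ for the algebraic and minimal tensor products, $\mathcal K$ for the compact operators, and $\mathcal Q$ for the universal UHF algebra, with trace $\mathrm{tr}$.

Suppose $A\otimes B$ is represented on $H$. Extending the representation of $A$ normally gives a representation of $A^{**}\otimes_{\max}B$. Call $\xi\in H$ *good* if it is annihilated by the kernel of $A^{**}\otimes_{\max}B\to A^{**}\otimes B$. Equivalently, its vector functional on $A^{**}\odot B$ is bounded for the minimal norm. The good vectors form a closed subspace invariant under $A$ and $B$.

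Local reflexivity is equivalent to property $C''$ ([EH], [BO, Proposition 9.2.5]). Thus $A$ is locally reflexive if and only if, for every separable unital $B$, every state on $A\otimes B$ is given by a good vector.

All vectors of an invariant subspace are good if the image of $A$ on it lies in a von Neumann algebra $M$ which commutes with $B$ and for which $M\odot B$ acts min-continuously. By Connes' theorem, the last condition holds when $M$ is injective.

**Theorem 2.1.** *Local reflexivity passes to subalgebras, quotients and split extensions* ([EH], [BO, Chapter 9]). *It also passes to inductive limits, minimal tensor products with exact algebras, and crossed products by discrete amenable groups* ([ZD1]).

In particular, it is invariant under stable isomorphism. The second half of the next proof follows the argument for exactness in [DS].

**Lemma 2.2.** *Let $B$ be separable and locally reflexive. Every crossed product $B\rtimes\mathbb R$ is locally reflexive. If $B$ is unital and $X$ is a full, countably generated correspondence over $B$ with injective unital left action, then its Toeplitz algebra $\mathcal T_X$ is locally reflexive.*

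*Proof.* By Green's imprimitivity theorem [Gr],
$$B\rtimes\mathbb R\subset(B\otimes C(\mathbb R/\mathbb Z))\rtimes\mathbb R\cong(B\rtimes\mathbb Z)\otimes\mathcal K.$$

Let $\mathcal T^{(k)}$ be the spectral subspaces of the gauge action on $\mathcal T_X$. The core $\mathcal T^{(0)}$ is the closure of the union of the algebras $B+\mathcal K(X)+\dots+\mathcal K(X^{\otimes n})$. Each is a split extension of its predecessor by $\mathcal K(X^{\otimes n})\subset\mathcal K\otimes B$. So the core is locally reflexive.

The crossed product $\mathcal T_X\rtimes\mathbb T$ is the closed span of the spaces $e_{ij}\otimes\mathcal T^{(i-j)}$. Since $X$ is full, its corner with $|i|,|j|\le m$ contains $e_{mm}\otimes\mathcal T^{(0)}$ as a full corner. Hence $\mathcal T_X\rtimes\mathbb T$ is locally reflexive, and so is $\mathcal T_X\otimes\mathcal K\cong(\mathcal T_X\rtimes\mathbb T)\rtimes\mathbb Z$. ∎

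Let $H$ be a countably generated Hilbert $\mathcal Q$-module with frame $(\xi_i)$. Its dimension is $\dim H=\sum_i\mathrm{tr}\langle\xi_i,\xi_i\rangle$. If $0<\dim H<\infty$, then
$$\tau_H(T)=(\dim H)^{-1}\sum_i\mathrm{tr}\langle\xi_i,T\xi_i\rangle$$
is a faithful trace on $\mathcal L(H)$. The right $R$-module $H\otimes_{\mathcal Q}L^2(R)$ has finite dimension, so its commutant is an amplification of $R$. Hence $(\mathcal L(H),\tau_H)$ embeds in $R$.

**Definition 2.3.** A *finite model* of a unital C\*-algebra $A$ is a unital embedding $A\subset\mathcal L(H)$ with $H$ as above.

The trace of a finite model has hyperfinite GNS representation, so it is amenable [Br, Theorem 3.2.2]. Since $\mathcal Q\otimes\mathcal Q\cong\mathcal Q$, a finite model of $A$ gives one of $\mathcal Q\otimes A$. By taking direct sums and tensoring with modules $r\mathcal Q$, where $r$ is a projection, we can multiply its dimension by any positive rational without changing its trace.

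## Chapter 3. A group containing a tower of expanders

Paths in this chapter have no backtracking. Geodesics are parametrized by arc length from their initial vertex.

### 3.1. The tower

Our graph $\mathcal X$ has vertex set $\bigsqcup_{n\ge n_0}V_n$, where $|V_n|=2^n$, and every edge joins consecutive levels. Put $\ell(x)=n$ for $x\in V_n$. Let $X_n$ be the subgraph induced on $V_n\cup V_{n+1}$.

**Proposition 3.1.1.** *If $\kappa>0$ is small enough and $n_0$ is large enough in terms of $\kappa$, there is such a graph with degrees at most $60$ and the following properties.*

* **(T1)** *Each $X_n$ has Cheeger constant at least $4$.*
* **(T2)** *Every cycle through a vertex $x$ has length at least $\kappa\ell(x)$.*
* **(T3)** *For each integer $L\ge1$ there is $\varepsilon_L>0$ such that every $W\subset V_n\cup\dots\cup V_{n+L}$ with $|W|\le\varepsilon_L2^n$ spans at most $(1+1/L)|W|$ edges.*

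*Proof.* For each $n$, independently choose twenty uniformly random bijections $V_{n+1}\to V_n\times\{0,1\}$. Join each $v\in V_{n+1}$ to the first coordinates of its images.

Before the two copies of $V_n$ are identified, this is a random lift of the graph with two vertices and twenty edges. By [Bo], its second largest eigenvalue is at most $2\sqrt{19}+o(1)$ with probability tending to one. So for large $n_0$ it is at most $9$ with probability at least $1/2$. Condition on this event for every $n$. The graphs $X_n$ remain independent and have Cheeger constant at least $11/2$.

A random bijection on $M$ points takes $m$ prescribed values with probability at most $(e/M)^m$. Hence any prescribed finite set of edges, each with the index of its bijection, is present with probability at most the product of the numbers $6\cdot2^{-n}$, where $n$ is the lower level of the edge.

Consider (T3). Let $1\le w\le 2^n/82$ and $m=\lfloor(1+1/L)w\rfloor+1$. The probability that some $w$-element subset of $V_n\cup\dots\cup V_{n+L}$ spans $m$ edges is at most
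$$\binom{2^{n+L+1}}{w}\binom{5w^2}{m}(6\cdot2^{-n})^m\le\big[C_L(w/2^n)^{1/L}\big]^w,$$
where $C_L$ depends only on $L$. Summing over $n$ with $w\le\varepsilon2^n$ gives at most $[C_L\varepsilon^{1/L}]^w/(1-2^{-1/L})$. Choose $\varepsilon_L$ so that the sum over $w$ is less than $2^{-L-2}$. Then (T3) fails with probability less than $1/4$.

Call a cycle *short* if it violates (T2). Two short cycles through one vertex of $V_n$ yield a connected subgraph meeting $V_n$, with $v\le3\kappa n$ vertices and $v+1$ edges. Describe it by a root in $V_n$, a plane spanning tree and two extra edges. Each tree edge contributes at most $480$ to the expected count, and there are at most $4^v$ plane trees. So the expected number of these subgraphs is at most
$$\sum_{n\ge n_0}\ \sum_{v\le3\kappa n}2^n\,1920^v\,\big(120v^2\,2^{v-n}\big)^2 .$$
This is less than $1/4$ for small $\kappa$ and large $n_0$.

Choose a graph which satisfies (T3) and whose short cycles are pairwise disjoint. Delete one edge from each short cycle. Every vertex loses at most one edge, so (T1) holds. ∎

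We also assume $\kappa\le1/10$ and $\kappa n_0\ge8$. By (T1), the Laplacians of the $X_n$ have a uniform spectral gap. In particular, there is a constant $\sigma$ such that every $L$-Lipschitz function $f$ on $X_n$, with mean $\bar f$, satisfies
$$|X_n|^{-1}\sum_{x\in X_n}|f(x)-\bar f|^2\le\sigma^2L^2. \tag{3.1}$$
Also, $X_n$ has diameter $O(n)$. Its degrees are at least $19$, so its girth is at most $3n$.

**Lemma 3.1.2.** *For each $L$ there is $\delta_L>0$ with the following property. If $E\subset\mathcal X$ has density at most $\delta_L$ in every level, there are probability measures $m_x$ $(x\in E)$, supported within distance $L$ of $x$, such that*
$$\|m_x-m_y\|_1\le6\,d(x,y)/L\qquad(x,y\in E,\ d(x,y)\le L).$$

*Proof.* Let $W$ be the $L$-neighborhood of $E$. Cut $W$ into slabs of $L$ consecutive levels. If $\delta_L$ is small, (T3) applies to every subset of each slab.

Fix a slab. By Hall's theorem, we can take $L$ copies of each edge and assign each copy to an endpoint, so that no vertex receives more than $L+1$. This assignment is a bipartite multigraph between edges and vertices. By König's theorem it is a union of $L+1$ matchings.

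Let $p_k(x)$ be the other end of the edge matched to $x$ in the $k$th matching, or $x$ if there is none. For each edge $xy$, we have $p_k(x)=y$ or $p_k(y)=x$ for at least $L$ values of $k$. Therefore the averages of $\delta_{p_k^j(x)}$, over all $k$ and $0\le j<L$, differ by at most $4/L$ at adjacent vertices.

Now average over the $L$ ways of placing the slabs. Each edge is cut once, so adjacent vertices of $W$ receive measures within $6/L$. Geodesics of length at most $L$ between points of $E$ lie in $W$. ∎

### 3.2. The group

Orient the edges upward. A labelling is *reduced* if distinct edges leaving a vertex have distinct labels, where a downward edge reads the formal inverse of its label.

We use Osajda's theorem [Os, Theorem 1] in the following form. Let $0<\lambda\le1/6$. Let $(\Theta_j)$ be disjoint finite connected graphs of bounded degree, with diameter at most a constant times the girth, and with $\lfloor\lambda\,\mathrm{girth}\,\Theta_j\rfloor>1$ strictly increasing. Then they have a reduced labelling by a finite set in which no path of length at least $\lambda\,\mathrm{girth}\,\Theta_j$ in $\Theta_j$ has the same label as any other path.

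**Proposition 3.2.1.** *For small $\kappa$ and large $n_0$, $\mathcal X$ has a reduced labelling by a finite set $S$ such that:*

* **(L1)** *A path starting at $x$, of length at least $\kappa\ell(x)/32$, is the only path with its label.*
* **(L2)** *If $1\le j\le\kappa n/2$, a reduced word of length $j$ can be read from at most $2\cdot240^{-j}2^n$ vertices of $V_n$.*

*Proof.* Fix an integer $Q\ge6/\kappa$ and put $a_j=Q^jn_0$. Let $\Theta_j$ be the part of $\mathcal X$ between levels $a_j$ and $a_{j+2}$. Its girth lies between $\kappa a_j$ and $3a_j$, and its diameter is $O(a_j)$.

Apply Osajda's theorem with $\lambda=\kappa/96$ to the even and the odd $\Theta_j$ separately. For each of these two families, record on an edge its upward label and the index $j$ modulo $4$. Use a dummy symbol if the family misses the edge. The resulting labelling is reduced.

The first $\lceil\kappa\ell(x)/32\rceil$ edges of a path from $x$ lie in some $\Theta_j$ with $a_j\le\ell(x)$. Any path with the same label as this segment stays in one graph of the same family, because of the recorded indices. Osajda's theorem gives (L1).

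Now add an independent random letter from $\{1,\dots,240\}$ to each edge. This preserves (L1). Fix an old word $w$ of length $j\le\kappa n/2$, readable from $N_w$ vertices of $V_n$, and fix $j$ new letters. The paths reading $w$ are simple by (T2), and each shares an edge with at most $j^2$ of them. So the number of these paths carrying the new letters has mean at most $240^{-j}2^n$ and variance at most $j^2N_w$.

Since $\sum_wN_w\le60^j2^n$, Chebyshev's inequality bounds the probability that (L2) fails by
$$\sum_{n\ge n_0}\ \sum_{j\le\kappa n/2}j^2(60\cdot240^3)^j2^{-n}.$$
This is less than $1$ for small $\kappa$ and large $n_0$. ∎

Let $\Gamma$ be generated by $S$, with the labels of closed paths in $\mathcal X$ as relators. There is a homomorphism $\mathrm{ht}:\Gamma\to\mathbb Z$ sending every $s\in S$ to $1$. Let $N$ be its kernel. The Cayley graph, with edges $x\to xs$, is bipartite. We write $|x|$ for word length.

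By (L1) and (T2), the labelling satisfies the graphical $Gr'(1/6)$ condition and has no nontrivial automorphism. Every label-preserving map from $\mathcal X$ to the Cayley graph is therefore an isometric embedding with convex image [GS, Lemma 2.15]. We call these images *cells*. The group acts freely on them by left translation.

Write $\ell_C(x)$ for the level of $x$ in a cell $C$, and put $\Lambda_C(x)=\kappa\ell_C(x)$. The function $\mathrm{ht}-\ell_C$ is constant on $C$. Condition (L1) gives:
$$\text{a path starting at }x\text{ and lying in two cells }C\ne C'\text{ has length}<\Lambda_C(x)/32. \tag{3.2}$$

**Lemma 3.2.2.** *Let $C$ be a cell, and let $a_n\ge0$ have finite sum $a$. Put $\xi(x)=(2^{-n}a_n)^{1/2}$ on level $n$ of $C$, and $\xi=0$ off $C$. Then $r(g)=\sum_x\xi(x)\xi(xg)$ satisfies $\|r\|_{\ell^2(\Gamma)}\le2a$.*

*Proof.* We have $\|\xi\|_2^2=r(1)=a$. The elements $g$ for which at most one $x$ has $x,xg\in C$ contribute at most $\sum_{x,y}\xi(x)^2\xi(y)^2=a^2$ to $\|r\|_2^2$.

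Consider any other $g\ne1$, and a geodesic word for it, of length $j$. By convexity, this word can be read in $C$ from each $x$ with $x,xg\in C$. By (L1), each such $x$ has $j<\Lambda_C(x)/32$. So (L2) gives
$$r(g)\le2\cdot240^{-j}\,2^{j/2}\sum_n\big(a_na_{n+\mathrm{ht}(g)}\big)^{1/2}\le2\cdot240^{-j}\,2^{j/2}a.$$
On the other hand, $\sum_{|g|=j}r(g)\le60^ja$. These elements of length $j$ therefore contribute at most $2\cdot2^{-j}a^2$. The total is at most $4a^2$. ∎

### 3.3. Geodesics and cells

**Lemma 3.3.1.** *Let $\alpha,\beta$ be distinct geodesics which meet exactly at their common endpoints. There are decompositions $\alpha=\alpha_1\cdots\alpha_k$ and $\beta=\beta_1\cdots\beta_k$, and distinct cells $C_i\supset\alpha_i\cup\beta_i$, such that:*

1. *$|\alpha_i|,|\beta_i|\ge\frac38\Lambda_{C_i}(x)$ for every vertex $x$ of $\alpha_i\cup\beta_i$;*
2. *the terminal vertices of $\alpha_i$ and $\beta_i$ are at distance at most $\frac16\min(|\alpha_i|,|\beta_i|)$;*
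3. *each of $|\alpha_i|,|\beta_i|$ is at least $3/8$ times the other.*

*Proof.* Take a reduced diagram for $\alpha\beta^{-1}$ [GS, Lemma 2.4]. It is a disc with two geodesic sides. By Strebel's classification [GS, Theorem 2.12], it is a single face or a chain of faces $\Pi_i$. Each face is bounded by a segment $\alpha_i$, a segment $\beta_i$ and at most two interior arcs.

The boundary of $\Pi_i$ is a cycle in a cell $C_i$. Consecutive cells differ because the diagram is reduced. By (3.2) and (T2), each interior arc has length less than $|\partial\Pi_i|/32$. Each geodesic side has length at most $|\partial\Pi_i|/2$, so each has length at least $\frac7{16}|\partial\Pi_i|$. This gives the three estimates.

If $C_i=C_j$ with $j>i+1$, convexity puts $\alpha_{i+1}$ in $C_i$. This contradicts (3.2). ∎

We call this configuration a *ladder*. For each $x\neq1$, choose a neighbor $p(x)$ closer to $1$, and put $p(1)=1$. Iterating $p$ gives a geodesic $\gamma_x$ from $x$ to $1$.

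Suppose $x,y$ are adjacent and $|y|=|x|+1$. Then $\gamma_y$, and the edge $yx$ followed by $\gamma_x$, are two geodesics from $y$. Either they are equal, or they bound a ladder starting at $y$ and coincide afterwards.

Define $c(x)=C$ if $\gamma_x$ begins with a segment of length at least $\Lambda_C(x)/4$ in the cell $C$. By (3.2), there is at most one such cell. If there is none, put $c(x)=x$. Finally, set
$$Y_m=\{x:\ c(x)\text{ is a cell and }\ell_{c(x)}(x)\ge m\}.$$

**Lemma 3.3.2.** *For each $r$ there is $m$ such that $c(x)=c(x')$ whenever $x,x'\in Y_m$ and $d(x,x')\le r$.*

*Proof.* Put $C=c(x)$, $C'=c(x')$ and $\Lambda=\Lambda_C(x)$. We may assume $\Lambda\le\Lambda_{C'}(x')$. For large $m$, we only use values of $\Lambda_C$ within distance $\Lambda$ of $x$, where $\frac23\Lambda\le\Lambda_C\le2\Lambda$. A path starting there and shared with another cell has length less than $\Lambda/16$.

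Say that a geodesic $\alpha$ satisfies $P(a)$ if $\alpha[a,\Lambda/4-a]\subset C$. Let $\alpha,\beta$ start at a vertex within distance $r$ of $x$, bound a ladder there, and coincide afterwards. We claim that, for integers $1\le a\le\Lambda/16$, if $\alpha$ satisfies $P(a)$ then $\beta$ satisfies $P(3a)$.

This is clear if the ladder ends by time $2a$. Otherwise, let $\alpha_i=\alpha[T,T']$ with $T\le2a<T'$. The segment
$$\alpha[\max(a,T),\min(T',\Lambda/4-a)]$$
lies in $C\cap C_i$. If $T'\ge\Lambda/4-a$, it has length at least $\Lambda/16$. Otherwise it has length at least $|\alpha_i|/2$. In both cases (3.2) forces $C_i=C$. By Lemma 3.3.1, $\beta_i$ starts by time $7T/6\le3a$ and has length at least $\Lambda/4$. This proves the claim.

Allowing for the shift of one edge, $P(a)$ for $\gamma_y$ implies $P(6a)$ for $\gamma_{y'}$ when $y,y'$ are adjacent vertices on a geodesic from $x$ to $x'$ and $a\le\Lambda/32$. Since $\gamma_x$ satisfies $P(1)$, the geodesic $\gamma_{x'}$ satisfies $P(6^r)$ if $m$ is large. So $C$ and $C'$ share a segment of length at least $\Lambda/4-2\cdot6^r\ge\Lambda/16$. Hence $C=C'$. ∎

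### 3.4. Flattening the word length

**Definition 3.4.1.** A function $f:\Gamma\to\mathbb C$ is *flat* if, for all $h\in\Gamma$, $g\in N$ and $\varepsilon>0$,
$$\lim_{n\to\infty}\ \sup_C\ 2^{-n}\,\big|\{x:\ c(x)=C,\ \ell_C(x)=n,\ |f(xhg)-f(xh)|>\varepsilon\}\big|=0 .$$

Since $N$ is normal, right translates of flat functions are flat.

**Proposition 3.4.2.** *There is a flat Lipschitz function $F:\Gamma\to\mathbb R$ with $F(y)\ge|y|/2$.*

*Proof.* For a cell $C$, take the mean of the word length on each level. Regard it as a function of height, and extend it constantly below the bottom of $C$. Composing with $\mathrm{ht}$ gives a function $P_C$ on $\Gamma$ which is invariant under $N$. By (3.1), the $P_C$ have a common Lipschitz constant $L_0\ge1$. Moreover, the proportion of any level of $C$ on which $\big||x|-P_C(x)\big|>j$ is at most $3\sigma^2/j^2$.

Start with $F_0(y)=|y|$ and $b_0=0$. Suppose $\big|F_{j-1}-|\cdot|\big|\le b_{j-1}$. Since the harmonic series diverges, we can choose $R_j$ and a function $\chi_j:\mathbb Z_{\ge0}\to[0,1]$, equal to $1$ on $[0,j]$ and to $0$ beyond $R_j$, with
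$$|\chi_j(t+1)-\chi_j(t)|\le\frac{2^{-j}}{b_{j-1}+j+(L_0+1)(t+j)}.$$
Put $b_j=b_{j-1}+j+(L_0+1)R_j$. Choose $m_j$ so that Lemma 3.3.2 holds for $r=2R_j+3j$, and so that $\kappa m_j/4\ge R_j+2b_j+j$. Let
$$G_j=\{x\in Y_{m_j}:\ \big||x|-P_{c(x)}(x)\big|\le j\},\qquad d_j(y)=d(y,G_j).$$

If $d_j(y)\le R_j+j$, let $P(y)=P_{c(x)}(y)$, where $x$ is a nearest point of $G_j$. Two such $y$ at distance at most $j$ use the same cell. Also
$$|P(y)-F_{j-1}(y)|\le b_{j-1}+j+(L_0+1)d_j(y).$$
Define
$$F_j=F_{j-1}+(\chi_j\circ d_j)\,(P-F_{j-1}),$$
the second term being zero where $d_j>R_j$. Then $\big|F_j-|\cdot|\big|\le b_j$.

If $d(y,y')\le j$ and $\chi=\chi_j(d_j(y'))$, our choice of $\chi_j$ gives
$$F_j(y')-F_j(y)=\chi\,\big(P(y')-P(y)\big)+(1-\chi)\big(F_{j-1}(y')-F_{j-1}(y)\big)+\epsilon, \tag{3.3}$$
where $|\epsilon|\le2^{-j}d(y,y')$. In particular, all $F_j$ are $(L_0+1)$-Lipschitz.

Points of $G_j$ have length at least $\kappa m_j/4$. So step $j$ only changes points with $|y|\ge2b_j+j$. Hence $F_j$ stabilizes pointwise to a Lipschitz function $F$. Considering the last step which changes $y$ shows that $\big|F(y)-|y|\big|\le|y|/2$.

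Finally, let $h\in\Gamma$, $g\in N$ and $j\ge|h|+|g|$. For $x\in G_j$ we have $F_j(xhg)=F_j(xh)$. Applying (3.3) at all later steps gives
$$|F(xhg)-F(xh)|\le2^{-j}|g|.$$
On a level $n\ge m_j$ of a cell $C$, the points with $c(x)=C$ which lie outside $G_j$ have density at most $3\sigma^2/j^2$. Thus $F$ is flat. ∎

## Chapter 4. Local reflexivity

We represent $C^*_r(\Gamma)$ on $\ell^2(\Gamma)$ by $(\rho_g\xi)(x)=\xi(xg)$, and $\ell^\infty(\Gamma)$ by multiplication.

### 4.1. Amenable subsets of the boundary

Let $\Omega$ be the Stone–Čech compactification of $\mathbb N\times\Gamma$, with $\Gamma$ acting on the right. The factor $\mathbb N$ will index a sequence of vectors. Subsets of $\Gamma$ or of $\mathbb N\times\Gamma$ are identified with the corresponding clopen subsets of $\Omega$. We write $\lim_\omega$ for the limit along $\omega\in\Omega$ of a function of $(i,x)$.

Call a Borel set $Z\subset\Omega$ *amenable* if there are Borel maps $\mu_k:Z\to\mathrm{Prob}(\Gamma)$ such that
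$$\|g\mu_k(\omega g)-\mu_k(\omega)\|_1\to0\qquad\text{whenever }\omega,\omega g\in Z.$$
The measures may equally be taken on any countable free $\Gamma$-set, since such a set maps equivariantly to $\Gamma$. The following lemma is standard.

**Lemma 4.1.1.** *Let $C(\Omega)$ and $\Gamma$ be covariantly represented on $H$, with $\pi(g)f\pi(g)^*=f(\,\cdot\,g)$. If $Z$ is amenable, they generate an injective von Neumann algebra on $1_{Z\Gamma}H$.*

*Proof.* Enumerate $\Gamma$. For $\omega\in Z\Gamma$, take the first $g$ with $\omega g\in Z$ and use the measures $g\mu_k(\omega g)$. This shows that $Z\Gamma$ is amenable, so we may assume that $Z$ is invariant.

Let $M$ be the generated algebra on $1_ZH$. On the injective algebra $C(\Omega)'$, consider the u.c.p. maps
$$E_k(T)=\sum_h\mu_k(\,\cdot\,)(h)\,\pi(h)T\pi(h)^*.$$
They fix $M'$. If $\nu$ is the spectral measure of a vector $\xi$, then
$$|\langle(\pi(g)E_k(T)\pi(g)^*-E_k(T))\xi,\xi\rangle|\le\|T\|\int\|g\mu_k(\omega g)-\mu_k(\omega)\|_1\,d\nu(\omega)\longrightarrow0.$$
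A cluster point of $(E_k)$ is therefore a conditional expectation onto $M'$. So $M'$ and $M$ are injective. ∎

Let $Y_\infty=\bigcap_mY_m$, a closed subset of $\Omega$.

**Lemma 4.1.2.** *The set $\Omega\setminus Y_\infty\Gamma$ is amenable.*

*Proof.* Let $V$ be the disjoint union of $\Gamma$ and the set of cells. It is a free $\Gamma$-set. For $\omega\notin Y_\infty\Gamma$ and $h\in\Gamma$, put
$$p_\omega(h)=\lim_\omega x^{-1}p(xh),\qquad c_\omega(h)=\lim_\omega x^{-1}c(xh).$$
The second limit exists in $V$, because only finitely many cells pass through a given vertex at bounded level.

Consider the ray $x_j=p_\omega^j(1)$ and the sequence $c_\omega(x_j)$. We define $\mu_k(\omega)$ in three cases.

* (a) If the sequence is eventually a fixed cell, take the point mass at that cell.
* (b) If infinitely many distinct cells occur, take the uniform measure on the first $k$ of them.
* (c) Otherwise, take $k^{-1}\sum_{j<k}\delta_{x_j}$.

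These maps are Borel. For $s\in S^{\pm1}$, the measure $s\mu_k(\omega s)$ is obtained by the same rule from the $p_\omega$-ray starting at $s$. It suffices to compare these two rays.

If they merge, they fall under the same case. The measures are then equal in case (a), and differ by $O(1/k)$ in cases (b) and (c).

Otherwise, $\gamma_x$ and $\gamma_{xs}$ give ladders whose lengths tend to infinity along $\omega$. By Lemma 3.3.1, the value of $c$ at the initial vertex of $\alpha_i$ is $C_i$. The same holds on the other side, where for $i=1$ we use the second vertex of $\beta_1$ and the inequality $\kappa n_0\ge8$.

Suppose first that, for some least $i$, the length of $\alpha_i$ tends to infinity along $\omega$. Then so does that of $\beta_i$. The initial vertex of $\alpha_i$ stays at bounded distance from $x$, so $x^{-1}C_i$ converges to a cell. Both limit rays eventually remain in that cell. They fall under case (a), with the same measure.

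In the remaining case, the limit is an infinite ladder with finite sides and distinct cells $C_1,C_2,\dots$. Let $v$ be a nonterminal vertex of $\alpha_i$, and suppose $c_\omega(v)$ is a cell $C\notin\{C_i,C_{i+1}\}$. The segment of length $\Lambda_C(v)/4$ following $v$ lies in $C$. By (3.2) and Lemma 3.3.1(1), it cannot contain all of $\alpha_{i+1}$. So it is covered by two segments shared with other cells. By (3.2), their total length is less than $3\Lambda_C(v)/32$, which is absurd.

The same argument applies to $\beta$. Thus the cells on both rays, in order of first appearance, are exactly $C_1,C_2,\dots$. Both rays fall under case (b), with the same measures. ∎

### 4.2. Flat coefficients

**Theorem 4.2.1.** *The C\*-algebra $\mathcal A\subset B(\ell^2\Gamma)$ generated by $C^*_r(\Gamma)$ and any countable family of bounded flat functions is locally reflexive.*

*Proof.* Let $B$ be separable and unital, faithfully represented on $H_B$ with infinite multiplicity. Every state on $\mathcal A\otimes B$ is a weak-$*$ limit of a sequence of vector states on $\ell^2(\Gamma,H_B)$. It is therefore a vector state on the ultrapower $H$ of this Hilbert space along a free ultrafilter $\mathcal U$ on $\mathbb N$.

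The algebra $C(\Omega)=\ell^\infty(\mathbb N\times\Gamma)$ acts on $H$ by multiplication, covariantly for the representation $\pi$ induced by $\rho$. Both commute with $B$. We shall prove that every vector of $H$ is good.

Call $\zeta\in1_{Y_\infty}H$ *light* if it has a representative $(\zeta_i)$, vanishing wherever $c(x)$ is not a cell, for which there are numbers $a_i(C,n)\geq0$ with
$$\sup_i\sum_{C,n}a_i(C,n)<\infty,\qquad\|\zeta_i(x)\|^2\le2^{-n}a_i(C,n)\quad\big(c(x)=C,\ \ell_C(x)=n\big).$$
Let $H_1$ be the closed span of the $\Gamma$-translates of light vectors. Multiplication by $\ell^\infty(\Gamma)$ or by $B$ preserves lightness. So $H_1$ is invariant under $\mathcal A\otimes B$.

**Step 1. $H$ is spanned by $H_1$ and the subspaces $1_{Z\Gamma}H$ with $Z$ amenable.**

By Lemma 4.1.2, it suffices to consider $\eta=(\eta_i)\in1_{Y_\infty}H$. We may assume that $\eta_i(x)=0$ unless $c(x)$ is a cell. Let $a_i(C,n)$ be the sum of $\|\eta_i(x)\|^2$ over the points with $c(x)=C$ and $\ell_C(x)=n$. For $K\in\mathbb N$, let $E_K$ consist of the pairs $(i,x)$ for which $c(x)=C$ is a cell and
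$$\|\eta_i(x)\|^2>K2^{-n}a_i(C,n),\qquad n=\ell_C(x).$$
Each $(1-1_{E_K})\eta$ is light. Putting $Z=Y_\infty\cap\bigcap_KE_K\subset\Omega$, we have
$$\eta=1_Z\eta+\lim_K(1-1_{E_K})\eta.$$

It remains to see that $Z$ is amenable. Given $L$, take $K\ge1/\delta_L$. For fixed $i$ and $C$, the points with $(i,x)\in E_K$ and $c(x)=C$ have density at most $1/K$ in every level of $C$. Lemma 3.1.2 assigns measures $m_{i,x}$ to them. The measures $x^{-1}m_{i,x}$ are supported in the ball of radius $L$. Hence
$$\mu_L(\omega)=\lim_\omega x^{-1}m_{i,x}$$
defines a continuous map on $Z$.

If $\omega,\omega g\in Z$, then $c(x)=c(xg)$ along $\omega$, by Lemma 3.3.2. Thus $\|g\mu_L(\omega g)-\mu_L(\omega)\|_1\le6|g|/L$ for $L\ge|g|$, as required.

By Lemma 4.1.1, all vectors in the subspaces $1_{Z\Gamma}H$ are good. We are left with $H_1$.

**Step 2. The case $\mathcal A=C^*_r(\Gamma)$.**

Let $\zeta$ be light, and let $\zeta_{i,C}$ be the restriction of $\zeta_i$ to $c^{-1}(C)$. Write $L(\Gamma)=\rho(\Gamma)''$. The formula
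$$f_i(z)=\sum_C\langle z\zeta_{i,C},\zeta_{i,C}\rangle$$
defines a bounded sequence of positive functionals on $L(\Gamma)\otimes B$, normal in the first variable.

Apply Lemma 3.2.2 to each cell and use the triangle inequality. This gives a constant $M$, independent of $i$ and $b$, such that $g\mapsto f_i(\rho_g\otimes b)$ has $\ell^2$-norm at most $M\|b\|$. Therefore
$$|f_i(x\otimes b)|\le M\|x\|_2\|b\|\qquad(x\in L(\Gamma),\ b\in B).$$
The weak-$*$ limit $f=\lim_{\mathcal U}f_i$ satisfies the same estimate. So it too is normal in the first variable.

The difference between $f_i(\rho_g\otimes b)$ and $\langle(\rho_g\otimes b)\zeta_i,\zeta_i\rangle$ consists of the terms with $c(x)\ne c(xg)$. By Lemma 3.3.2, there is $m$ such that each of these has $x\notin Y_m$ or $xg\notin Y_m$. Since $\zeta\in1_{Y_\infty}H$, the difference tends to zero along $\mathcal U$.

Thus the vector functional of $\zeta$ on $C^*_r(\Gamma)^{**}\odot B$ is the composition of $f$ with the canonical map to $L(\Gamma)\otimes B$. It is min-bounded, so $\zeta$ is good. This proves that $C^*_r(\Gamma)$ is locally reflexive.

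**Step 3. The general case.**

Let $\phi$ be bounded and flat, $h\in\Gamma$ and $g\in N$. The function $x\mapsto\phi(xhg)-\phi(xh)$ annihilates every light vector. Indeed, such a vector gives no mass in the limit to bounded levels. On high levels, the set where this function exceeds $\varepsilon$ in modulus has uniformly small density, and hence small mass. It follows that $\phi$ commutes with $\pi(N)$ on $H_1$.

Let $\mathcal C$ be the unital abelian C\*-algebra generated on $H_1$ by the translates of our flat functions. The algebras $\mathcal C$, $C^*_r(N)$ and $B$ act on $H_1$ with commuting ranges. The action of $C^*_r(N)\odot B$ is min-continuous and $\mathcal C$ is nuclear, so they give a representation of $\mathcal C\otimes C^*_r(N)\otimes B$.

Fix $s\in S$. Then $\Gamma=N\rtimes\langle s\rangle$, and $\pi(s)$ normalizes the first two factors. Since $\mathbb Z$ is amenable, we obtain a representation of $\mathcal A'\otimes B$ on $H_1$, where
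$$\mathcal A'=(\mathcal C\otimes C^*_r(N))\rtimes\mathbb Z.$$
By Step 2 and Theorem 2.1, $\mathcal A'$ is locally reflexive. Its weak closure on $H_1$ therefore acts min-continuously with $B$. That weak closure contains the image of $\mathcal A$, so every vector of $H_1$ is good. ∎

## Chapter 5. The examples

### 5.1. A Wiener–Hopf algebra

Let $F$ be given by Proposition 3.4.2, with Lipschitz constant $L$. By (3.1), there is a constant $M$ with the following property. On every copy of $X_n$ in a cell, $F$ differs from its mean by more than $M$ on less than one twentieth of each of the two levels. Fix
$$K\ge\max(L+1,\,2M+1),\qquad u=K\,\mathrm{ht}-F,$$
and an integer $q>(2|S|)^{2K}$.

For $t\in\mathbb R$, consider the cone $\Gamma_t=\{y:u(y)+t>0\}$. On it, $K\,\mathrm{ht}(y)>|y|/2-t$. Hence
$$\sum_{y\in\Gamma_t}q^{-\mathrm{ht}(y)}\le q^{t/K}\sum_{y\in\Gamma}q^{-|y|/2K}<\infty. \tag{5.1}$$

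Let $\mathcal A$ be generated by $C^*_r(\Gamma)$ and the bounded flat functions $y\mapsto F(ys)-F(y)$, for $s\in S$. Let $\mathcal A^{(k)}$ consist of its elements whose $(y,y')$ entry vanishes unless $\mathrm{ht}(y')-\mathrm{ht}(y)=k$. Let $\mathcal O_q$ be the Cuntz algebra, with generators $S_1,\dots,S_q$ and gauge spectral subspaces $\mathcal O_q^{(k)}$. Define the unital C\*-algebra
$$D=\overline{\mathrm{span}}\ \bigcup_{k\in\mathbb Z}\mathcal A^{(k)}\odot\mathcal O_q^{(k)}\ \subset\ \mathcal A\otimes\mathcal O_q.$$
It is locally reflexive by Theorems 4.2.1 and 2.1. The functions $y\mapsto u(yg)-u(y)$ belong to $\mathcal A$. So $\alpha_v=\mathrm{Ad}\,e^{ivu}$, $v\in\mathbb R$, defines a point-norm continuous flow on $D$.

Let $\mathcal W\subset C_b(\mathbb R,B(\ell^2\Gamma)\otimes\mathcal O_q)$ be generated by the functions
$$t\longmapsto f(u+t)\,d\qquad\big(f\in C_0((-\infty,\infty]),\ d\in D\big).$$

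**Lemma 5.1.1.** *$\mathcal W$ is locally reflexive and KK-equivalent to $0$.*

*Proof.* Represent $B(\ell^2\Gamma)\otimes\mathcal O_q$ spatially on $\mathcal H$. Translation in $t$ is a continuous action on $\mathcal W$. The regular representation of $\mathcal W\rtimes\mathbb R$ on $L^2(\mathbb R,\mathcal H)$ induced by evaluation at $0$ is faithful, since the translates of that evaluation separate $\mathcal W$. Its range is the closed span of the products $w\,k(\partial)$, where $w\in\mathcal W$, $k\in C_0(\mathbb R)$, and $\partial$ is the self-adjoint generator of translations.

Conjugate by the unitary which translates the variable $t$ by $u$. This sends $f(u+t)$ to $f(t)$ and fixes $k(\partial)$. It sends $d$ to the $D$-valued function $\tilde d=\alpha_{\partial}(d)$, up to the sign convention for $\partial$. The products $\tilde d\,k(\partial)$ span a dense subspace of $D\otimes C_0(\partial)$.

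Put $E=C_0((-\infty,\infty])\rtimes\mathbb R$, acting on $L^2(\mathbb R)$. The operators $f(t)$ and $\tilde d$ are multipliers of $D\otimes E$, and the products $f(t)\tilde d\,k(\partial)$ span a dense subspace of it. Consequently
$$\mathcal W\rtimes\mathbb R\cong D\otimes E.$$

The algebra $E$ is nuclear. So $\mathcal W\otimes\mathcal K\cong(D\otimes E)\rtimes\mathbb R$ is locally reflexive, by Takai duality and Lemma 2.2.

A crossed product by $\mathbb R$ is KK-equivalent to the suspension of its coefficient algebra [FS]. Since $C_0((-\infty,\infty])$ is contractible, $E$ is KK-equivalent to $0$. The same then holds for $D\otimes E$ and for $\mathcal W$. ∎

Put $\varphi(v)=\min(1,\max(v,0))$, and let $\Phi\in\mathcal W$ be the function $t\mapsto\varphi(u+t)$. Let $A_0=\overline{\Phi\mathcal W\Phi}$. Let $A_1$ be obtained from $A_0$ by adjoining a new unit.

**Proposition 5.1.2.** *$A_1$ is locally reflexive, is KK-equivalent to $\mathbb C$, and has a finite model.*

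*Proof.* Elements of $D$ are multipliers of $\mathcal W$. For $s\in S$ we have $u(ys^m)\ge u(y)+m$. Therefore
$$\sum_{|\mu|=m}(\rho_{s^m}\otimes S_\mu)\,\Phi\,(\rho_{s^m}\otimes S_\mu)^*\ \ge\ \varphi(u+t+m),$$
where $S_\mu$ runs over the products of $m$ generators of $\mathcal O_q$. The ideal generated by $\Phi$ thus contains every $f(u+t)$, and hence equals $\mathcal W$. By [LB], $A_0$ is stably isomorphic to $\mathcal W$. This proves the first two assertions.

The core $\mathcal O_q^{(0)}$ is UHF, and $\mathcal O_q^{(k)}$ is a Hilbert module over it of dimension $q^k$. For $a\in A_0$, the operator $a(t)$ is supported on $\Gamma_t$. Its $(y,y')$ entry lies in $\mathcal O_q^{(\mathrm{ht}(y')-\mathrm{ht}(y))}$. It therefore acts on
$$H_t=\bigoplus_{y\in\Gamma_t}\delta_y\otimes\mathcal O_q^{(-\mathrm{ht}(y))}.$$
This action is zero only if $a(t)=0$, because $\mathcal O_q^{(k)}\mathcal O_q^{(k)*}$ spans the core for every $k$. By (5.1), $H_t$ has finite dimension.

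Induce these modules along a unital embedding of the core in $\mathcal Q$. Take their direct sum over rational $t$, after rescaling so that the dimensions are summable. This represents $A_0$ faithfully. Add a copy of $\mathcal Q$ on which $A_1$ acts through its canonical character. The result is a finite model of $A_1$. ∎

### 5.2. Failure of quasidiagonality

Fix a cell and identify it with $\mathcal X$. Put
$$B=\prod_{n\ge n_0}B(\ell^2X_n),\qquad I=\bigoplus_{n\ge n_0}B(\ell^2X_n).$$
For $x,x'\in\mathcal X$, let $E_{xx'}=\rho_{x^{-1}x'}\otimes e_{xx'}$. Define
$$e_n=2^{-n}\sum_{x,x'\in V_n}E_{xx'},\qquad v_n=2^{-n-1/2}\sum_{x'\in V_{n+1},\ x\in V_n}E_{x'x}.$$

The space $\ell^2\Gamma\otimes\ell^2\mathcal X$ is the direct sum, over $g\in\Gamma$, of the closed spans of $\{\delta_{gx}\otimes\delta_x:x\in\mathcal X\}$. On each summand, the $E_{xx'}$ are the ordinary matrix units of the cell $g\mathcal X$. So $e_n$ projects onto the constant functions on level $n$, and $v_n$ is a partial isometry from $e_n$ to $e_{n+1}$.

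**Lemma 5.2.1.** *The sequences $(e_n)$, $(e_{n+1})$ and $(v_n)$ belong to $C^*_r(\Gamma)\otimes B$. The image of $(e_n)$ in $C^*_r(\Gamma)\otimes(B/I)$ is zero.*

*Proof.* Write the Laplacian of $X_n$ in the matrix units $E_{xx'}$. Only $1$ and the operators $\rho_s^{\pm1}$, $s\in S$, occur. So the sequence of Laplacians lies in $C^*_r(\Gamma)\odot B$. By the uniform spectral gap, the sequence $(\Pi_n)$ of their kernel projections lies in $C^*_r(\Gamma)\otimes B$. Now
$$e_n=3\cdot1_{V_n}\Pi_n1_{V_n},\qquad e_{n+1}=\tfrac32\,1_{V_{n+1}}\Pi_n1_{V_{n+1}},\qquad v_n=\tfrac3{\sqrt2}\,1_{V_{n+1}}\Pi_n1_{V_n},$$
where the indicator functions act on the second factor. This proves the first assertion.

For finite $\Sigma\subset\Gamma$ we have $\|(1_\Sigma\otimes1)e_n(1_\Sigma\otimes1)\|\le2^{-n}|\Sigma|$. Thus every finite compression of the image of $(e_n)$ in $B(\ell^2\Gamma)\otimes(B/I)$ is zero. ∎

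The group elements occurring in $e_n$ have height $0$, and those in $v_n$ have height $-1$. Averaging over the gauge action shows that $(e_n)$ and $(e_{n+1})$ lie in $C^*_r(N)\otimes B$. It also shows that $(v_n\otimes S_j^*)$ lies in $D\otimes B$, after reordering the tensor factors. Put
$$T_n=\Phi e_n\Phi,\qquad W_{j,n}=\Phi\,(v_n\otimes S_j^*)\,\Phi.$$
Then $T=(T_n)$, $T^+=(T_{n+1})$ and $W_j=(W_{j,n})$ are elements of $A_0\otimes B$. Evaluating at large $t$ shows that $\|T_n\|=1$ for every $n$.

**Lemma 5.2.2.** *In $A_1\otimes B$,*
$$\sum_{j=1}^qW_j^*\big(T^+-\tfrac12\big)W_j\ \ge\ \tfrac13T-\tfrac1{50}. \tag{5.2}$$

*Proof.* Fix $n$, $t$ and one of the cell summands above. Let $\xi_n$ be $\Phi(t)$ applied to the constant unit vector on level $n$. Put $\theta_n=\|\xi_n\|^2$, the mean of $\varphi(u+t)^2$ on that level.

On this summand, $T_n=\xi_n\xi_n^*$ and $W_{j,n}=\xi_{n+1}\xi_n^*\otimes S_j^*$. Since $\sum_jS_jS_j^*=1$, the left side of (5.2) is
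$$\theta_{n+1}\big(\theta_{n+1}-\tfrac12\big)T_n.$$

Suppose $\theta_n\ge1/20$. Then some point of level $n$ has $u+t>0$ and has $F$ within $M$ of its mean on $X_n$. On at least nineteen twentieths of level $n+1$ we therefore have $u+t>K-2M\ge1$. So $\theta_{n+1}\ge19/20$, and the coefficient of $T_n$ exceeds $1/3$.

If $\theta_n<1/20$, the coefficient is at least $-1/16$ and $\|T_n\|<1/20$ on this summand. Since $(\frac1{16}+\frac13)/20<\frac1{50}$, the inequality holds in this case too. ∎

**Theorem 5.2.3.** *$A_1$ is not quasidiagonal.*

*Proof.* Let $\psi_k:A_1\to M_{n(k)}$ be asymptotically multiplicative u.c.p. maps. We also write $\psi_k$ for their tensor products with identity maps. Approximating by finite sums of elementary tensors shows that they are asymptotically multiplicative on $A_1\otimes B$. So for all large $k$, (5.2) gives
$$\sum_j\psi_k(W_j)^*\big(\psi_k(T^+)-\tfrac12\big)\psi_k(W_j)\ \ge\ \tfrac13\psi_k(T)-\tfrac1{10}.$$
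Fix such a $k$. Reading this inequality in each coordinate of $B$, we find that, for every $n$,
$$\|\psi_k(T_{n+1})\|\le\tfrac12\quad\Longrightarrow\quad\|\psi_k(T_n)\|\le\tfrac3{10}. \tag{5.3}$$

The map $a\mapsto\psi_k(\Phi a\Phi)$ is completely positive on $C^*_r(N)$. By Lemma 5.2.1, $\psi_k(T)$ has zero image in $M_{n(k)}\otimes(B/I)$. In other words, $\|\psi_k(T_n)\|\to0$ as $n\to\infty$. Downward induction using (5.3) now gives $\|\psi_k(T_{n_0})\|\le1/2$.

This holds for all large $k$. If the $\psi_k$ were asymptotically isometric, they would induce an injective $*$-homomorphism into $\prod M_{n(k)}/\bigoplus M_{n(k)}$. That map would be completely isometric, contradicting $\|T_{n_0}\|=1$. ∎

### 5.3. Passing to a simple algebra

**Lemma 5.3.1.** *Let $E$ be separable, unital and locally reflexive. Suppose that it satisfies the UCT and has a finite model with trace $\tau$. Given $\varepsilon>0$, there is a unital inclusion $E\subset E'$ such that:*

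1. *$E'$ is separable, is locally reflexive and satisfies the UCT;*
2. *$E'$ has a finite model whose trace extends $\tau$;*
3. *there is a u.c.p. map $E'\to E$ fixing $E$;*
4. *every nonzero positive element of $E$ is full in $E'$;*
5. *every tracial state $\tau'$ on $E'$ satisfies $\tau'|_E\ge(1-\varepsilon)\tau$.*

*Proof.* Put $B=\mathcal Q\otimes E$. Take a finite model $H$ of $B$, with trace $\mathrm{tr}\otimes\tau$ and dimension $d\in(1-\varepsilon,1)$. The exterior tensor product $X=H\otimes E$ is a full Hilbert $B$-module. Let $B$ act on the left through its action on $H$, and put $E'=\mathcal T_X$.

Lemma 2.2 gives local reflexivity. The inclusion $B\subset\mathcal T_X$ is a KK-equivalence [Pi, Theorem 4.4], so (1) holds. For (3), compose the vacuum expectation onto $B$ with $\mathrm{tr}\otimes\mathrm{id}$.

For any finite model $H'$ of $B$, we have $X\otimes_BH'\cong H\otimes_{\mathcal Q}H'$. Since $\mathcal Q$ has a unique trace, this module has dimension $d\dim H'$, and its normalized trace on $B$ is $\tau_H$. The faithful Fock representation of $E'$ on
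$$\bigoplus_{n\ge0}X^{\otimes n}\otimes_BH$$
is therefore a finite model, of dimension $d/(1-d)$, whose trace extends $\tau_H$. This proves (2).

For $\xi\in H$, let $T_\xi\in E'$ be the creation operator of $\xi\otimes1$. Then
$$T_\xi^*bT_\xi=\langle\xi,b\xi\rangle\otimes1\in\mathcal Q\otimes1\qquad(b\in B).$$
If $b$ is positive and nonzero, this is nonzero for some $\xi$. Simplicity of $\mathcal Q$ gives (4).

Finally, let $(\xi_i)$ be a frame for $H$. The finite partial sums of $\sum_iT_{\xi_i}T_{\xi_i}^*$ are at most $1$. For $b\ge0$ and any tracial state $\tau'$ on $E'$, it follows that
$$\tau'(b)\ge\sum_i\tau'(T_{\xi_i}^*bT_{\xi_i})=\sum_i\mathrm{tr}\langle\xi_i,b\xi_i\rangle=d\,\tau_H(b).$$
This proves (5). ∎

**Proof of the Main Theorem.** Start with $A_1$ and apply Lemma 5.3.1 repeatedly, with $\varepsilon\to0$. Let $A$ be the inductive limit of the resulting sequence $A_1\subset A_2\subset\cdots$.

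By Theorem 2.1, $A$ is locally reflexive. The UCT passes to inductive limits whose connecting maps have contractive c.p. left inverses [Br, Proposition 6.2.2]. So (1) and (3) of the lemma show that $A$ satisfies the UCT. Every nonzero ideal of $A$ meets some $A_k$, so (4) shows that $A$ is simple.

By (2), the traces of the finite models define a trace $\tau$ on $A$. By (5), every tracial state dominates $\tau$, and hence equals it. The factor $\pi_\tau(A)''$ is infinite dimensional and is generated by the increasing hyperfinite subalgebras $\pi_\tau(A_k)''$. It is therefore isomorphic to $R$, and $\tau$ is amenable.

Finally, $A$ contains $A_1$, so it is not quasidiagonal. Since $\tau$ is faithful, it is not a quasidiagonal trace. ∎

## Chapter 6. Consequences and questions

### 6.1. Consequences

In the notation of [Br], the algebra of the Main Theorem satisfies
$$\mathrm T(A)=\mathrm{AT}(A)=\mathrm{UAT}(A)=\{\tau\},\qquad\mathrm{AT}(A)_{\mathrm{QD}}=\mathrm{UAT}(A)_{\mathrm{QD}}=\emptyset.$$
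Ozawa's theorem shows that the hypothesis of [Br, Corollary 6.6.5] fails. We now see that its conclusion fails as well.

**Corollary 6.1.1.** *The hyperfinite II$_1$-factor contains a weakly dense, simple, separable, locally reflexive C\*-subalgebra which satisfies the UCT and is not quasidiagonal.*

*Proof.* Take $\pi_\tau(A)$. ∎

**Corollary 6.1.2.** *Gabe's theorem becomes false if exactness is replaced by local reflexivity, even for simple unital algebras with a unique trace.*

The failure of exactness is visible in the construction. The element $T\in A_1\otimes B$ of Section 5.2 has zero image in $A_1\otimes(B/I)$, although all its coordinates have norm one. This cannot happen for an exact algebra, so the present obstruction does not reach the exact case.

### 6.2. Questions

1. Is every amenable trace on an exact C\*-algebra quasidiagonal, without assuming the UCT?
2. Does the algebra of the Main Theorem embed in $\prod M_{n(k)}/\bigoplus M_{n(k)}$? The proof of Theorem 5.2.3 uses complete positivity, so it only excludes embeddings with a u.c.p. lift.
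3. Is there a natural condition, strictly between exactness and local reflexivity, under which faithful amenable traces on algebras satisfying the UCT are quasidiagonal?

## Bibliography

[BK] B. Blackadar and E. Kirchberg, *Generalized inductive limits of finite-dimensional C\*-algebras*, Math. Ann. 307 (1997).

[Bo] C. Bordenave, *A new proof of Friedman's second eigenvalue theorem and its extension to random lifts*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[LB] L. G. Brown, *Stable isomorphism of hereditary subalgebras of C\*-algebras*, Pacific J. Math. 71 (1977).

[Br] N. P. Brown, *Invariant means and finite representation theory of C\*-algebras*, Mem. Amer. Math. Soc. 184 (2006), no. 865.

[BO] N. P. Brown and N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

[Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).

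[DS] K. Dykema and D. Shlyakhtenko, *Exactness of Cuntz–Pimsner C\*-algebras*, Proc. Edinb. Math. Soc. 44 (2001).

[EH] E. Effros and U. Haagerup, *Lifting problems and local reflexivity for C\*-algebras*, Duke Math. J. 52 (1985).

[FS] T. Fack and G. Skandalis, *Connes' analogue of the Thom isomorphism for the Kasparov groups*, Invent. Math. 64 (1981).

[Ga] J. Gabe, *Quasidiagonal traces on exact C\*-algebras*, J. Funct. Anal. 272 (2017).

[Gr] P. Green, *The structure of imprimitivity algebras*, J. Funct. Anal. 36 (1980).

[GS] D. Gruber and A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, Ann. Inst. Fourier 68 (2018); numbering as in arXiv:1408.4488.

[HLS] N. Higson, V. Lafforgue and G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).

[Ki] E. Kirchberg, *Commutants of unitaries in UHF algebras and functorial properties of exactness*, J. Reine Angew. Math. 452 (1994).

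[Ku] A. Kumjian, *On certain Cuntz–Pimsner algebras*, Pacific J. Math. 217 (2004).

[LN] M. Laca and S. Neshveyev, *KMS states of quasi-free dynamics on Pimsner algebras*, J. Funct. Anal. 211 (2004).

[Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).

[Oz] N. Ozawa, *The hyperfinite II$_1$ factor is not quasidiagonal*, arXiv:2609.08892.

[Pi] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).

[Ri] M. Rieffel, *Connes' analogue for crossed products of the Thom isomorphism*, Contemp. Math. 10 (1982).

[Sa] H. Sako, *A generalization of expander graphs and local reflexivity of uniform Roe algebras*, arXiv:1208.5642.

[TWW] A. Tikuisis, S. White and W. Winter, *Quasidiagonality of nuclear C\*-algebras*, Ann. of Math. 185 (2017).

[Wa] S. Wassermann, *C\*-algebras associated with groups with Kazhdan's property T*, Ann. of Math. 134 (1991).

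[ZD1] Y. Zhao and Z. Dong, *Co-amenability and local reflexivity of C\*-algebras*, arXiv:2611.33578.

[ZD2] Y. Zhao and Z. Dong, *A locally reflexive and nonexact reduced group C\*-algebra*, arXiv:2612.04945.
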